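# Every recursively enumerable set of primes is the algebraic characteristic set of a matroid

Claude

*Autonomous unpublished manuscript*

**Abstract.** The algebraic characteristic set of a matroid consists of the characteristics of the fields over which it is algebraic. We determine which sets occur: they are the cofinite sets containing $0$ and the recursively enumerable sets of primes. We also determine all possible pairs of a linear and an algebraic characteristic set. The proof encodes Diophantine equations in generalized Dowling geometries over the division ring of additive polynomials, and then inflates weak representations to representations of a single matroid. Finally, for each prime $p$ we give a matroid which is algebraic in characteristic $p$ and whose dual is algebraic over no field.

## 1. Introduction

### 1.1. Characteristic Sets

We compare two ways of representing a matroid.

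**Definition 1.1.** A matroid $M=(E,r)$ is *algebraic* over a field $K$ if there are elements $(z_q)_{q\in E}$ of an extension field with $r(T)=\operatorname{trdeg}_K K(z_q:q\in T)$ for all $T\subseteq E$. It is *linear* over a division ring $\Delta$ if $r$ is the rank function of a family of vectors in a left $\Delta$-vector space.

The *algebraic characteristic set* $\chi_A(M)$ is the set of characteristics of fields over which $M$ is algebraic. The *linear characteristic set* $\chi_L(M)$ is defined in the same way, again using only fields.

Both sets lie in $\mathbb P\cup\{0\}$, where $\mathbb P$ is the set of primes. By results of Rado and Vámos, $\chi_L(M)$ is either finite and omits $0$, or is cofinite and contains $0$. Kahn [Kah82] completed the proof that all such sets occur. Moreover $\chi_L(M)\subseteq\chi_A(M)$, and by Ingleton [Ing71], $0\in\chi_A(M)$ implies $0\in\chi_L(M)$. See [Oxl11, Chapter 6] for these facts.

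The algebraic counterpart of Kahn's theorem has been studied since the 1980s [Lin85, Gor88, EH91, CV22].

**Problem 1.2.** Which subsets of $\mathbb P\cup\{0\}$ are algebraic characteristic sets?

Our main result answers this question.

**Theorem 1.3.** *Let $L\subseteq A\subseteq\mathbb P\cup\{0\}$. There is a matroid $M$ with $\chi_L(M)=L$ and $\chi_A(M)=A$ if and only if one of the following holds:*

1. *$0\in L$ and $L$ is cofinite;*
2. *$0\notin A$, the set $L$ is finite, and $A$ is recursively enumerable.*

*In the second case $M$ can be computed from $L$ and a program enumerating $A$.*

For example, the Mersenne primes form an algebraic characteristic set. There are infinite algebraic characteristic sets of density zero, and others with no density. There is also one fixed matroid for which no algorithm decides, given $p$, whether it is algebraic in characteristic $p$.

Linear characteristic sets are invariant under duality. Algebraic ones are not.

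**Theorem 1.4.** *For every prime $p$ there is a matroid on $12p+18$ elements which is algebraic in characteristic $p$ and whose dual is not algebraic over any field.*

### 1.2. Related Work

Lindström [Lin85] realized the singletons $\{p\}$ as algebraic characteristic sets, and Gordon [Gor88] found further finite sets. Evans and Hrushovski [EH91] coordinatized projective planes in algebraically closed fields by endomorphisms of one-dimensional groups. They obtained a characteristic set which is neither finite nor cofinite. Cartwright and Varghese [CV22] proved the cases of Theorem 1.3 in which $A$ is finite or cofinite. They also showed that the densities of algebraic characteristic sets are dense in $[0,1]$.

Boege and Yashfe [BY26] proved that algebraicity of matroids is undecidable. Their reduction fixes $p$, relates the additive and multiplicative groups, and starts from equations over $\mathbb F_p(x)$. Problem 1.2 requires one encoding that works for all primes at once. The effective part of Theorem 1.3 gives another proof of their result.

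Our method comes from the work of Kühne and Yashfe on $c$-arrangements [KY19]. They encode a presentation in a generalized Dowling geometry, allow weak representations, inflate these to a polymatroid independent of the representation, and expand the polymatroid to a matroid. We follow this plan with a different inflation, which can be undone for algebraic representations. It is built from the secret sharing scheme in which each qualified set gets its own additive shares, cf. [ISN87]. Von Staudt constructions over division rings also appear in [EH91, KPY23].

Whether algebraic matroids are closed under duality is a classical question, cf. [Oxl11, Section 6.7]. We recall a recent announcement of a counterexample by Larson and Le, which we have not been able to verify. We therefore claim no priority for the failure of duality itself. The dual of our example is a tensor product with $U_{2,3}$. Such products are related to linearity over division rings in [BGI+25], and duals of tensor products are studied in [BDG+24].

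### 1.3. Diophantine Sets

Write $\mathbb N=\{0,1,2,\dots\}$. We use the theorem of Davis, Putnam, Robinson and Matiyasevich in the following standard form.

**Theorem 1.5** ([Mat93]). *From a program enumerating $A\subseteq\mathbb N$ one can compute a finite system of equations of the forms*
$$n_i=1,\qquad n_i+n_j=n_l,\qquad n_in_j=n_l$$
*such that $A$ is the set of values of $n_1$ in its solutions over $\mathbb N$.*

### 1.4. Structure of the Paper

Section 2 sketches the argument and Section 3 collects background. Sections 4 and 5 turn a system of ring equations into a matroid. Section 6 constructs the systems we need. Theorems 1.3 and 1.4 are proved in Sections 7 and 8.

## 2. Outline of the Proof

A generalized Dowling geometry is a triangle with a copy of each generator of a presentation on each side. Collinear triples express relations $xy=z$, and one extra point expresses a relation $x+y=1$. An algebraic representation of this configuration solves the relations in the division ring generated by the endomorphisms of a one-dimensional algebraic group. A cubic equation forces the group to be the additive group. So in characteristic $p$ we are solving equations in a division ring $D_p$, generated by $\overline{\mathbb F}_p$ and the Frobenius map.

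Different solutions produce different accidental dependencies among the points. An undecidability proof can run through a finite list of matroids, but we need the same matroid for every prime. We therefore inflate the configuration. Every set of points whose rank is not prescribed receives extra vectors which together span the whole plane. After this the rank function no longer depends on the solution, and the original points can be recovered as intersections.

It remains to do arithmetic in $D_p$ without mentioning $p$. The group relation $tct^{-1}=c^2$ forces $c$ to have finite order. Averaging over the powers of $c$ then extracts a single term from a geometric series in $t$. This lets us say that an element is a power of $t$, and from there we define addition and multiplication of exponents. Finally, if $waw^{-1}=a+1$, then $w^n$ commutes with $a$ exactly when $p$ divides $n$.

## 3. Preliminaries

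### 3.1. Transcendence Degree

Passing to the algebraic closure of the base field does not change an algebraic matroid. So let $K\subseteq\Omega$ be algebraically closed fields, with $\Omega$ of infinite transcendence degree over $K$.

Let $X$ be a collection of elements, subfields, or $\Omega$-points of $K$-varieties. We write $\langle X\rangle$ for the algebraic closure of the field they generate over $K$, and $h(X)$ for its transcendence degree over $K$. Put $h(X\mid Y)=h(X,Y)-h(Y)$. We often use the inequality
$$h(\langle X\rangle\cap\langle Y\rangle)\le h(X)+h(Y)-h(X,Y).$$

The *locus* of a point $u$ over $\langle Y\rangle$ is the smallest closed subvariety defined over $\langle Y\rangle$ which contains $u$. It is geometrically irreducible of dimension $h(u\mid Y)$. The next lemma is standard, cf. [DL87].

**Lemma 3.1.** *Let $U,U',V$ be algebraically closed subfields of finite transcendence degree over $K$. If*
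$$h(U\mid U')=h(U\mid V)=h(U\mid U',V),$$
*then $h(U\mid U'\cap V)$ has the same value. The same holds for finite-dimensional subspaces of a vector space, with $h$ the dimension of the span.*

*Proof.* Write $U=\langle u\rangle$ for a finite tuple $u$. Its loci over $U'$ and over $V$ contain its locus over $\langle U',V\rangle$. All three are irreducible of the same dimension, so they coincide. The smallest field of definition of this variety lies in $U'\cap V$.

For subspaces, the hypothesis says $U\cap U'=U\cap(U'+V)=U\cap V$. This space therefore equals $U\cap U'\cap V$. ∎

### 3.2. One-dimensional Groups

We refer to [EH91, BCD22] for the following facts. A connected one-dimensional algebraic group $G$ over $K$ is $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve. We write it additively. A nonzero homomorphism between two such groups is an *isogeny*: it is surjective with finite kernel. If there is an isogeny in one direction, there is one in the other.

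The ring $\operatorname{End}(G)$ of endomorphisms over $K$ has a division ring of left fractions $\operatorname{End}^0(G)$. There are three cases.

- If $G=\mathbb G_a$ and $\operatorname{char}K=0$, it is $K$.
- If $G=\mathbb G_a$ and $\operatorname{char}K=p>0$, it is the ring of fractions $K(F)$ of the twisted polynomial ring $K[F]$, where $Fa=a^pF$ for $a\in K$.
- Otherwise it is $\mathbb Q$, an imaginary quadratic field, or a quaternion algebra over $\mathbb Q$.

We put $D_p=\overline{\mathbb F}_p(F)$ for $p\in\mathbb P$, and $D_0=\overline{\mathbb F}_0=\overline{\mathbb Q}$.

**Lemma 3.2.** *Let $g_1,\dots,g_n$ be independent generic points of $G$. For $v\in\operatorname{End}(G)^n$ put $v\cdot g=\sum_i v_i(g_i)$. Then $h(v^1\cdot g,\dots,v^m\cdot g)$ is the dimension of the left $\operatorname{End}^0(G)$-span of $v^1,\dots,v^m$. In particular, a matroid linear over $D_p$ is algebraic in characteristic $p$.*

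*Proof.* Replacing $v^j$ by $\alpha v^j+\beta v^i$, where $i\neq j$ and $\alpha\ne0$, changes neither side. So we may assume that the vectors are in row echelon form. The points $v^j\cdot g$ from the nonzero rows, together with the $g_i$ from the non-pivot columns, are $n$ points generating $\langle g_1,\dots,g_n\rangle$. Hence they are independent. For the last claim, clear denominators on the left. ∎

We also need the one-dimensional case of Hrushovski's group configuration theorem.

**Theorem 3.3** ([EH91, Section 2], [Pil96, Chapter 5]). *Let $b_1,b_2,b_3,c_{12},c_{23},c_{13}\in\Omega$ with $h(b_1,b_2,b_3)=3$. Suppose that each of the three triples $\{b_i,b_j,c_{ij}\}$, and the triple $\{c_{12},c_{23},c_{13}\}$, is dependent but pairwise independent. After an independent extension of $K$, there are a connected one-dimensional group $G$ over $K$ and independent generic points $g_1,g_2,g_3$ of $G$ with*
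$$\langle b_i\rangle=\langle g_i\rangle,\qquad \langle c_{ij}\rangle=\langle g_i-g_j\rangle.$$

Here an *independent extension* replaces $K$ by an algebraically closed extension of finite transcendence degree which is algebraically independent from the given elements. After applying an automorphism of $\Omega$ fixing $K$ and these elements, it is also independent from any further finite set of elements. Thus it changes none of the ranks under consideration.

### 3.3. Presentations

A *system* is a finite set of equations between polynomials with integer coefficients in noncommuting unknowns. We bring systems into a normal form.

**Definition 3.4.** A *presentation* $\langle S\mid R\rangle$ consists of a finite set $S$ of symbols, including a symbol $e$, and a finite set $R$ of relations of the forms $xy=z$ and $x+y=1$. We require that $R$ contain $xe=x$ and $ex=x$ for each $x\in S$. A *solution* in a division ring $\Delta$ is a map $S\to\Delta\setminus\{0\}$ satisfying the relations.

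**Lemma 3.5.** *From a system $\Sigma$ one can compute a presentation with the following property. If the presentation has a solution in $\Delta$, so does $\Sigma$. The converse holds if $\Delta$ is infinite.*

*Proof.* Replace each unknown by a difference of two symbols. After expanding and moving terms, each equation reads $m_1+\dots+m_k=m'_1+\dots+m'_l$, where each term is a product of symbols. The empty product is $e$. Name these products by new symbols, using relations $xy=z$.

Introduce symbols $s_0,\dots,s_k$ and $s'_0=s_0,s'_1,\dots,s'_l$ with the conditions
$$s_{i-1}+m_i=s_i,\qquad s'_{j-1}+m'_j=s'_j,\qquad es_k=s'_l.$$
Finally, replace each condition $u+v=w$ by $wx=u$, $wy=v$, $x+y=1$, with new symbols $x,y$.

A solution of these relations clearly solves $\Sigma$. Conversely, in an infinite division ring every element is a difference of two nonzero elements, and $s_0$ can be chosen so that no partial sum vanishes. ∎

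**Lemma 3.6.** *Let $\operatorname{char}K=p>0$. A system with a solution in $K(F)$ has a solution in $D_p$.*

*Proof.* By Lemma 3.5 it suffices to treat a presentation. Write the value of each symbol $x$ as $f_x^{-1}g_x$, with nonzero $f_x,g_x\in K[F]$. Nonzero twisted polynomials have nonzero common left multiples. Hence $xy=z$ holds if and only if there are nonzero $r,s,u\in K[F]$ with
$$rf_x=uf_z,\qquad rg_x=sf_y,\qquad sg_y=ug_z.$$
Similarly, $x+y=1$ holds if and only if there are nonzero $r,s$ with $rf_x=sf_y=rg_x+sg_y$.

Fix the degrees of all these twisted polynomials. The identities become polynomial equations over $\mathbb F_p$ in their coefficients, with the leading coefficients required to be nonzero. By the Nullstellensatz, they have a solution in $\overline{\mathbb F}_p$ if they have one in $K$. ∎

## 4. Dowling Geometries with Addition

In this section we encode a presentation in a configuration of points and lines. Only some of its ranks are prescribed.

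**Definition 4.1.** A *configuration* consists of a finite set $E$, a triple $B\subseteq E$, and a family of other triples, called *lines*, which cover $E$. Its *faces* are the subsets of $B$ and the subsets of lines. For a face $T$, put $r(T)=2$ if $T$ is a line and $r(T)=|T|$ otherwise.

A *weak representation* is a family $(z_q)_{q\in E}$ of total rank three in which every face $T$ has rank $r(T)$. It is *linear* if the $z_q$ are vectors, and *algebraic* if they are elements of $\Omega$ and rank means $h$.

**Definition 4.2.** Let $\langle S\mid R\rangle$ be a presentation. The configuration $\mathcal C_{S,R}$ has $B=\{b_1,b_2,b_3\}$, three points $x^{(1)},x^{(2)},x^{(3)}$ for each $x\in S$, and a point $a_{x,y}$ for each relation $x+y=1$. Its lines are:

1. $\{b_1,b_2,x^{(1)}\}$, $\{b_2,b_3,x^{(2)}\}$ and $\{b_1,b_3,x^{(3)}\}$ for each $x\in S$;
2. $\{x^{(1)},y^{(2)},z^{(3)}\}$ for each relation $xy=z$;
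3. $\{a_{x,y},x^{(1)},b_3\}$, $\{a_{x,y},y^{(3)},b_2\}$ and $\{a_{x,y},e^{(1)},e^{(2)}\}$ for each relation $x+y=1$.

**Proposition 4.3.** *A presentation has a solution in $\Delta$ if and only if $\mathcal C_{S,R}$ has a weak linear representation over $\Delta$.*

*Proof.* Given a solution, send $B$ to the standard basis of $\Delta^3$ and put
$$x^{(1)}\mapsto(1,-x,0),\quad x^{(2)}\mapsto(0,1,-x),\quad x^{(3)}\mapsto(1,0,-x),\quad a_{x,y}\mapsto(1,-x,-y).$$
The vectors on each line have distinct supports, so they are pairwise independent. A triple of type (2) is dependent exactly when $xy=z$, since
$$(1,-x,0)+x\,(0,1,-y)=(1,0,-xy).$$
The last triple of type (3) is dependent exactly when $1-x-y=0$. The other lines are visibly dependent.

Conversely, take a weak representation and use the vectors of $B$ as a basis. By the lines of type (1), $x^{(i)}$ is proportional to a vector of the displayed form, with some $x_i\neq 0$ in place of $x$. Rescale the basis so that $e_1=e_2=1$. Each relation $xy=z$ gives $x_1y_2=z_3$. In particular, $xe=x$ and $ex=x$ give $x_1=x_3=x_2$. Call this element $x$. The first two lines of type (3) force $a_{x,y}$ to be proportional to $(1,-x,-y)$, and the third gives $x+y=1$. ∎

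The next proposition is a version of the coordinatization in [EH91]. We include a proof because our representations may be degenerate.

**Proposition 4.4.** *Suppose $\mathcal C_{S,R}$ has a weak algebraic representation over $K$. After an independent extension of $K$, it has a weak linear representation over $\operatorname{End}^0(G)$ for some connected one-dimensional group $G$ over $K$.*

*Proof.* We identify the points with their representatives in $\Omega$. Apply Theorem 3.3 to $b_1,b_2,b_3,e^{(1)},e^{(2)},e^{(3)}$ to obtain $G$ and $g=(g_1,g_2,g_3)$. By Lemma 3.2 it suffices to show that each point $q$ satisfies $\langle q\rangle=\langle v\cdot g\rangle$ for some $v\in\operatorname{End}(G)^3$.

Fix $x\in S$ and put $K_i=\langle x^{(i)}\rangle$. Let $C_1,C_2,C_3\subseteq G^2$ be the loci of $(g_1,g_2)$ over $K_1$, of $(g_2,g_3)$ over $K_2$, and of $(g_1,g_3)$ over $K_3$. They are irreducible curves.

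Put $d=g_3-g_2$ and $d'=g_1-g_2$. Since $d$ is generic over $\langle g_1,g_2\rangle$, the locus of $(g_1,g_3)$ over $\langle K_1,d\rangle$ is $C_1+(0,d)$. The relation $xe=x$ gives $K_3\subseteq\langle K_1,d\rangle$, so this curve lies in $C_3$ and hence equals it. The relation $ex=x$ is treated in the same way. We obtain
$$C_1+(0,d)=C_3=C_2+(d',0).$$
In particular the three curves have the same stabilizer $H\subseteq G^2$.

**Claim.** *$H$ is infinite.*

Suppose it is finite. Then only finitely many translations carry $C_2$ to $C_1$, so $d$ and $d'$ are defined over $\langle K_1,K_2\rangle$. Comparing transcendence degrees gives $\langle K_1,K_2\rangle=\langle d,d'\rangle$. Thus
$$K_1\subseteq\langle d,d'\rangle\cap\langle g_1,g_2\rangle=\langle d'\rangle.$$
So $K_1=\langle g_1-g_2\rangle$, and $C_1$ is a coset of the diagonal. Its stabilizer is infinite, which proves the claim.

It follows that each $C_i$ is a coset of the identity component $H^0$. This group is defined over $K_1$ and over $K_2$. These two fields are distinct, since otherwise both would equal $\langle b_1,b_2\rangle\cap\langle b_2,b_3\rangle=\langle b_2\rangle$. Hence $H^0$ is defined over $K_1\cap K_2=K$.

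One of the two factors of $G^2$ maps onto $G^2/H^0$, so this quotient has an isogeny to $G$. Thus there is a nonzero homomorphism $(\alpha,\beta):G^2\to G$ over $K$ which is constant on each $C_i$. Its value $\alpha g_1+\beta g_2$ on $C_1$ is defined over $K_1$ and generic over $K$. Therefore $K_1=\langle\alpha g_1+\beta g_2\rangle$. The same argument applies to $K_2$ and $K_3$.

Finally, $a_{x,y}$ lies in $\langle x^{(1)},b_3\rangle\cap\langle y^{(3)},b_2\rangle$, a field of transcendence degree at most one. The two corresponding planes in $\operatorname{End}^0(G)^3$ share a nonzero vector $v\in\operatorname{End}(G)^3$. By Lemma 3.2 the point $v\cdot g$ is defined over this field, so $\langle a_{x,y}\rangle=\langle v\cdot g\rangle$. ∎

## 5. Inflation

We now replace a configuration by a single matroid. Fix a configuration on $E$. A *polymatroid* will mean an integer-valued, monotone, submodular set function which vanishes on $\emptyset$.

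### 5.1. The Inflated Rank Function

Let $W=E\times\{1,2\}$, and write $\overline T$ for the projection of $T\subseteq W$ to $E$. Call $T$ *small* if $\overline T$ is a face, and *large* otherwise. Put
$$m(T)=3\sum_{Q\subseteq W\text{ large}}\min\bigl(|Q\cap T|,\,|Q|-1\bigr).$$
A small set contains no large set, so $m(T)=\sum_{w\in T}m(\{w\})$ for small $T$.

**Definition 5.1.** The *inflation* of the configuration is the following function $\rho$ on the subsets of $W\cup\{*\}$. For $T\subseteq W$,
$$\rho(T\cup\{*\})=3+m(T),\qquad \rho(T)=\begin{cases}r(\overline T)+m(T),&T\text{ small},\\ 3+m(T),&T\text{ large}.\end{cases}$$

**Proposition 5.2.** *If the configuration has a weak linear representation over $\Delta$, then $\rho$ is the rank function of a family of subspaces over $\Delta$.*

*Proof.* Let the weak representation $(z_q)$ lie in $V=\Delta^3$. For each large $Q$, identify $V$ with the diagonal of $V^Q$. Glue the spaces $V^Q$ along their diagonals. This gives a space $\widehat V\supseteq V$ with
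$$\widehat V/V=\bigoplus_{Q\text{ large}}V^Q/V.$$
Let $V_{Q,w}\subseteq V^Q$ be the coordinate subspace of $w\in Q$. Define
$$U_*=V,\qquad U_w=\Delta z_{\overline w}+\sum_{Q\ni w}V_{Q,w}.$$
Write $U_T=\sum_{w\in T}U_w$. Any $|Q|-1$ coordinate subspaces of $V^Q$ form a direct complement of the diagonal. Hence $\dim(U_T+V)=3+m(T)$.

If $T$ is large, the term $Q=T$ shows that $V\subseteq U_T$. If $T$ is small, the subspaces $V_{Q,w}$ with $w\in T$ are independent modulo $V$, and their dimensions add up to $m(T)$. The vectors $z_{\overline w}$ contribute a further $r(\overline T)$. ∎

### 5.2. Recovering the Configuration

The second copy of each point is there to make Lemma 3.1 applicable.

**Proposition 5.3.** *If $\rho$ is the rank function of a family of algebraically closed subfields over $K$, then the configuration has a weak algebraic representation over $K$. If $\rho$ is the rank function of a family of subspaces, then it has a weak linear representation over the same division ring.*

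*Proof.* We treat both cases together. Call the members of the family $U_w$, and put $V=U_*$. For $q\in E$ the set $\{(q,1),(q,2)\}$ is small. So Definition 5.1 gives
$$h(U_{q,1}\mid U_{q,2})=h(U_{q,1}\mid V)=h(U_{q,1}\mid U_{q,2},V)=m(\{(q,1)\}).$$
Put $Z_q=U_{q,2}\cap V$. By Lemma 3.1, $h(U_{q,1}\mid Z_q)=m(\{(q,1)\})$.

Let $T$ be a face and $T_i=T\times\{i\}$. Then
$$h(Z_T)\le h(U_{T_2})+h(V)-h(U_{T_2},V)=r(T).$$
On the other hand,
$$r(T)+m(T_1)=h(U_{T_1})\le h(Z_T)+\sum_{q\in T}h(U_{q,1}\mid Z_q)=h(Z_T)+m(T_1).$$
Thus $h(Z_T)=r(T)$. In particular each $Z_q$ has rank one. All of them lie in $V$, which has rank three. Choosing a generator of each $Z_q$ gives a weak representation. ∎

### 5.3. Expansions

Suppose $\rho$ is a polymatroid. Take disjoint sets $X_w$ of size $\rho(\{w\})$, and write $X_T=\bigcup_{w\in T}X_w$. The *free expansion* of $\rho$ is the matroid on their union with rank function
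$$X\mapsto\min_T\bigl(\rho(T)+|X\setminus X_T|\bigr),$$
cf. [Oxl11, Chapter 11]. The set $X_T$ has rank $\rho(T)$. Hence a linear or algebraic representation of the expansion gives a family of subspaces or subfields with rank function $\rho$.

**Lemma 5.4.** *If $\rho$ is the rank function of subspaces $U_w$ over an infinite division ring $\Delta$, then its free expansion is linear over $\Delta$.*

*Proof.* We choose a vector in $U_w$ for each element of $X_w$, one at a time. Consider the finitely many subspaces $Y$ spanned by some of the given subspaces and some of the earlier vectors. A vector space over $\Delta$ is not a finite union of proper subspaces. So we can choose the next vector $x\in U_w$ outside every such $Y$ that does not contain $U_w$. Then
$$\dim(Y+\Delta x)=\min\bigl(\dim Y+1,\ \dim(Y+U_w)\bigr)$$
for all these $Y$. Applying this to the vectors of a set $X$, from the last to the first, gives the rank formula of the expansion. ∎

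The next theorem combines the results so far.

**Theorem 5.5.** *Let $\Sigma$ be a system containing the equation $y^3=y+1$. One can compute a matroid $M_\Sigma$ such that*
$$\chi_L(M_\Sigma)=\{p:\Sigma\text{ has a solution in }\overline{\mathbb F}_p\},\qquad \chi_A(M_\Sigma)=\{p:\Sigma\text{ has a solution in }D_p\},$$
*where $p$ ranges over $\mathbb P\cup\{0\}$.*

*Proof.* Take the presentation from Lemma 3.5, its configuration, and the inflation $\rho$.

Suppose $\rho$ is not a polymatroid. By Lemma 3.5 and Propositions 4.3 and 5.2, $\Sigma$ then has no solution in any infinite division ring. In this case let $M_\Sigma$ be the Vámos matroid, which is algebraic over no field [IM75].

Otherwise let $M_\Sigma$ be the free expansion of $\rho$. If $\Sigma$ has a solution in an infinite division ring, the same results and Lemma 5.4 show that $M_\Sigma$ is linear over it. Together with Lemma 3.2, this proves both inclusions "$\supseteq$".

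If $M_\Sigma$ is linear over a field of characteristic $p$, then $\Sigma$ has a solution in that field by Propositions 5.3 and 4.3. By the Nullstellensatz it has one in $\overline{\mathbb F}_p$.

If $M_\Sigma$ is algebraic in characteristic $p$, then Propositions 5.3, 4.4 and 4.3 give a solution in $\operatorname{End}^0(G)$, for a group $G$ in characteristic $p$. If $G\neq\mathbb G_a$, every element of this ring has degree at most two over $\mathbb Q$. This is impossible, as $y^3-y-1$ is irreducible over $\mathbb Q$. So $G=\mathbb G_a$. We obtain a solution in $D_p$ from Lemma 3.6 if $p>0$, and from the Nullstellensatz if $p=0$. ∎

## 6. Arithmetic in $D_p$

In this section $p$ is a prime. None of the equations we write depends on $p$. We use the fact that a root of unity in a division ring of characteristic $p$ has order prime to $p$.

### 6.1. Powers

**Lemma 6.1.** *Let $c,t\in D_p$ be nonzero with $tc=c^2t$. Then $c^{2^k}=c$ for some $k\ge1$.*

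*Proof.* Both elements lie in $\mathbb F_{p^d}(F)$ for some $d$. This division ring has dimension $d^2$ over its central subfield $Z=\mathbb F_p(F^d)$. The elements $t^ict^{-i}=c^{2^i}$, for $i\geq 0$, are roots in the field $Z(c)$ of the minimal polynomial of $c$ over $Z$. So two of them coincide. Conjugating by a power of $t^{-1}$ gives the claim. ∎

Fix such $c$ and $t$, and let $k$ be minimal. Then $c$ is a root of unity, and the elements $c^{2^i}$ with $0\le i<k$ are distinct.

**Definition 6.2.** We write $\operatorname{Pow}(\nu,\mu)$ if there are $\mu',\kappa,x\in D_p$ with
$$\mu\mu'=1,\qquad \mu c=\kappa\mu,\qquad \kappa c=c\kappa,\qquad(\kappa x-xc)(1-\nu)=1-\mu.$$

**Proposition 6.3.** *Let $\nu\neq0$ satisfy $\nu c=c^2\nu$. Then $\operatorname{Pow}(\nu,\mu)$ holds if and only if $\mu=\nu^n$ for some $0\le n<k$.*

*Proof.* Suppose $\mu=\nu^n$ with $0\le n<k$. Put
$$\kappa=c^{2^n},\qquad x=\sum_{i=0}^{n-1}\bigl(\kappa-c^{2^i}\bigr)^{-1}\nu^i.$$
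Since $\nu^ic=c^{2^i}\nu^i$, we get $\kappa x-xc=\sum_{i<n}\nu^i$. The equations follow.

Conversely, suppose the equations hold. Let $N$ be the order of $c$, which is also the order of its conjugate $\kappa$. Define an additive map
$$\pi(u)=\frac1N\sum_{j=0}^{N-1}\kappa^{-j}uc^j.$$
It has the following properties.

1. $\pi(\kappa x-xc)=0$, because the sum telescopes.
2. $\pi(us)=\pi(u)s$ whenever $s$ commutes with $c$.
3. Suppose $uc=c'u$, where $c'$ commutes with $\kappa$ and $(c')^N=1$. Then $\pi(u)=\frac1N\sum_j(\kappa^{-1}c')^ju$. This is $u$ if $c'=\kappa$, and $0$ otherwise.

Multiply the last equation of Definition 6.2 on the right by $\sum_{i<k}\nu^i$:
$$(\kappa x-xc)(1-\nu^k)=\sum_{i=0}^{k-1}\nu^i-\sum_{i=0}^{k-1}\mu\nu^i.$$
Now apply $\pi$. As $\nu^k$ commutes with $c$, the left side becomes $0$ by (1) and (2).

On the right, (3) applies to $\mu\nu^i$ with $c'=\kappa^{2^i}$. This equals $\kappa$ only for $i=0$, so the second sum becomes $\mu$. Property (3) also applies to $\nu^i$ with $c'=c^{2^i}$. So the first sum becomes $\nu^n$ if $\kappa=c^{2^n}$ for some $0\le n<k$, and $0$ if there is no such $n$. Since $\mu\ne0$, we conclude that $\mu=\nu^n$. ∎

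### 6.2. Changing the Base

To multiply exponents, we need to raise different elements to the same power. We write $\operatorname{Exp}(v,\mu,v')$ if $v'c=cv'$ and $\operatorname{Pow}(vt,v'\mu)$.

**Corollary 6.4.** *Let $v\ne0$ commute with $c$ and $t$, and let $0\le n<k$. Then $\operatorname{Exp}(v,t^n,v')$ holds if and only if $v'=v^n$.*

*Proof.* Proposition 6.3 applies to $\nu=vt$. So the condition says that $v'$ commutes with $c$ and that $v't^n=v^jt^j$ for some $0\le j<k$. This holds if $v'=v^n$. Conversely, conjugating $c$ by the two sides gives $c^{2^n}=c^{2^j}$. Hence $j=n$ and $v'=v^n$. ∎

### 6.3. Prescribing the Characteristic

**Theorem 6.5.** *From a program enumerating $A\subseteq\mathbb P$ one can compute a system $\Sigma_A$ which has a solution in $D_p$ if and only if $p\in A$. It has no solution in any field.*

*Proof.* Take the equations in $n_1,\dots,n_s$ given by Theorem 1.5. The unknowns of $\Sigma_A$ are $c,t,w,a$, the pairs $\mu_i,w_i$ for $1\le i\le s$, and separate auxiliary unknowns for each inverse and each occurrence of $\operatorname{Pow}$. The equations express the following.

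1. The elements $c,t,w$ are invertible, and
$$tc=c^2t,\qquad wc=cw,\qquad wt=tw,\qquad wa=(a+1)w.$$
2. $\operatorname{Pow}(t,\mu_i)$ and $\operatorname{Exp}(w,\mu_i,w_i)$ for each $i$.
3. $w_i=w$ for each equation $n_i=1$, and $w_iw_j=w_l$ for each equation $n_i+n_j=n_l$.
4. $\operatorname{Exp}(w_i,\mu_j,w_l)$ for each equation $n_in_j=n_l$.
5. $w_1a=aw_1$.

Condition (1) cannot hold in a field.

Take a solution in $D_p$. By (1), $w^naw^{-n}=a+n$ for all $n\ge0$. A finite order of $w$ would therefore be divisible by $p$, so $w$ has infinite order. By (2), Proposition 6.3 and Corollary 6.4, there are integers $0\le n_i<k$ with $\mu_i=t^{n_i}$ and $w_i=w^{n_i}$. By (3), (4) and Corollary 6.4, these integers solve the Diophantine equations. Hence $n_1\in A$, and in particular $n_1$ is prime. By (5), $p$ divides $n_1$. Thus $p=n_1\in A$.

Conversely, let $p\in A$ and take a solution $(n_i)$ with $n_1=p$. Choose $j$ so large that the prime-to-$p$ part $N$ of $p^j-2$ exceeds every $2^{n_i}$. This is possible, since $N=p^j-2$ for odd $p$ and $N=2^{j-1}-1$ for $p=2$.

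Let $c\in\overline{\mathbb F}_p$ have order $N$, and put $t=F^j$. Then $tc=c^{p^j}t=c^2t$. As $N$ divides $2^k-1$, we have $k>n_i$ for all $i$. Next choose $d$ with $c\in\mathbb F_{p^d}$, put $w=F^d$, and choose $a\in\overline{\mathbb F}_p$ with $a^{p^d}=a+1$. This gives (1). With $\mu_i=t^{n_i}$ and $w_i=w^{n_i}$, conditions (2)–(5) hold as well. ∎

## 7. Proof of Theorem 1.3

**Necessity.** If $0\in\chi_A(M)$, then $0\in\chi_L(M)$ and $\chi_L(M)$ is cofinite, by the facts in Section 1.1. If $0\notin\chi_A(M)$, then $\chi_L(M)$ is finite. It remains to see that $\chi_A(M)$ is recursively enumerable.

An algebraic representation remains one over the subfield generated by the coefficients of one polynomial relation for each circuit. Hence a prime $p$ lies in $\chi_A(M)$ if and only if some domain $\mathbb F_p[y_1,\dots,y_l,(z_q)_{q\in E}]/I$ gives a representation over the field generated by the $y_i$. Primality of $I$ and all the transcendence degrees can be computed by elimination theory. So we can enumerate $\chi_A(M)$ by running through all $p$, $l$ and $I$.

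**Sufficiency.** In both cases we apply Theorem 5.5 to a system containing $y^3=y+1$, where $y$ occurs in no other equation. This equation has a solution in every $\overline{\mathbb F}_p\subseteq D_p$.

*Case 1.* Let $\alpha$ be the product of the primes outside $A$, and $\lambda$ the product of the primes outside $L$. Add the equations
$$\alpha z=1,\qquad \lambda u+(ab-ba)v=1.$$
They have a solution in $\overline{\mathbb F}_p$ exactly when $p\in L$. Since $D_p$ is noncommutative for $p>0$, they have a solution in $D_p$ exactly when $p\in A$.

*Case 2.* Let $\lambda$ be the product of the primes in $L$. Add the equations of $\Sigma_A$ from Theorem 6.5, each multiplied by $\lambda$. If $p\in L$, they hold trivially in $\overline{\mathbb F}_p$ and in $D_p$. If $p\notin L$, they are equivalent to $\Sigma_A$. They then have no solution in $\overline{\mathbb F}_p$, and have one in $D_p$ exactly when $p\in A$. This includes $p=0$, since $D_0$ is a field. Every step of the construction is effective. ∎

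## 8. Proof of Theorem 1.4

We first show that an algebraic tensor product with $U_{2,3}$ forces linearity. The stabilizer argument in the proof is known as Ziegler's lemma [Zie06]. We then construct an algebraic matroid whose dual is a tensor product violating this conclusion.

### 8.1. Forcing Linearity

**Proposition 8.1.** *Let $P$ be a connected matroid of rank at least two on $E$. Let $y_{iq}\in\Omega$, for $i\in\{1,2,3\}$ and $q\in E$, satisfy*
$$h(y_{jT},y_{kT'})=r_P(T)+r_P(T'),\qquad h(y_{1q},y_{2q},y_{3q})=2$$
*for all $j\ne k$, all $T,T'\subseteq E$ and all $q\in E$. Here $y_{jT}=(y_{jq})_{q\in T}$. Then $P$ is linear over a division ring.*

*Proof.* We regard $(y_{iq})$ as an array with three rows. Any two entries of a column are independent, and the third is algebraic over them.

*Step 1: each column comes from a group.* Fix $q\in E$. By the hypotheses on $P$, it lies in a circuit $C$ containing two further elements $f,l$. Adjoin to $K$ all columns indexed by $C\setminus\{q,f,l\}$. Over the resulting field, any two rows of the $3\times3$ array on $\{q,f,l\}$ are independent copies of $U_{2,3}$.

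Adjoin also $y_{3l}$, and call the algebraic closure $K'$. Over $K'$ this array has rank three. Each of the rows $1,2$ and the columns $q,f$ is still dependent and pairwise independent. Moreover, $y_{1l}$ and $y_{2l}$ are now algebraic over each other, and so are $y_{3q}$ and $y_{3f}$. So Theorem 3.3 applies over $K'$ to
$$(b_1,b_2,b_3,c_{12},c_{23},c_{13})=(y_{1q},y_{2q},y_{1l},y_{3q},y_{2f},y_{1f}).$$
Column $q$ has rank two over both $K$ and $K'$. Hence, over an extension of $K$ independent from this column, there are a connected one-dimensional group $G_q$ and points $u_q,v_q$ with
$$\langle y_{1q}\rangle=\langle u_q\rangle,\qquad\langle y_{2q}\rangle=\langle v_q\rangle,\qquad\langle y_{3q}\rangle=\langle u_q+v_q\rangle.$$
This statement involves only column $q$. After applying an automorphism fixing $K$ and that column, the extension is independent from the whole array. We do this for each $q$ in turn and enlarge $K$ accordingly.

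*Step 2: the rows come from a subgroup.* Let $X,Y,Z\subseteq\prod_qG_q$ be the loci over $K$ of $u=(u_q)$, $v=(v_q)$ and $u+v$. All have dimension $r_P(E)$. As $u$ and $v$ are independent, $X+Y\subseteq Z$. Hence $X+y=Z$ for every $y\in Y$. So the stabilizer of $X$ contains $Y-Y$ and has dimension at least $\dim X$. Thus $X$ is a coset of a connected subgroup $H$. Translating by a $K$-point, we see that $P$ is the matroid of the coordinates of a generic point of $H$.

*Step 3: linearity.* For a circuit $C$, the projection $H_C$ of $H$ to $\prod_{q\in C}G_q$ has codimension one. Each $G_q$ with $q\in C$ maps nontrivially to the quotient by $H_C$, because $C\setminus\{q\}$ is independent. So these groups are isogenous. Since $P$ is connected, all $G_q$ are isogenous to a single group $G$. Applying isogenies, we may assume $H\subseteq G^E$.

Put $\Delta=\operatorname{End}^0(G)$. Let $J\subseteq\Delta^E$ be the left span of the homomorphisms $G^E\to G$ which vanish on $H$. The support of a nonzero vector of $J$ is dependent in $P$. Conversely, for each circuit $C$, an isogeny $G^C/H_C\to G$ gives a nonzero vector of $J$ supported in $C$. So the images of the standard basis vectors in $\Delta^E/J$ represent $P$. ∎

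### 8.2. The Construction

Fix $p$, and put $n=p+1$ and $K=\overline{\mathbb F}_p$. Following Lazarson [Laz58], let $\Lambda\subseteq\mathbb Z^n$ consist of the standard basis vectors $\varepsilon_i$, their sum $\mathbf 1$, and the vectors $\mathbf 1-\varepsilon_i$. Let $N_+$ and $N_\times$ be the matroids of $\Lambda$ over $\mathbb F_p$ and over $\mathbb Q$. Both are connected.

These two matroids are not linear over a common division ring. Indeed, in a representation of either one we can normalize the $\varepsilon_i$ and $\mathbf 1$ to their usual values. The element $\mathbf 1-\varepsilon_i$ lies in the span of $\mathbf 1,\varepsilon_i$ and in the span of the $\varepsilon_j$ with $j\ne i$. So it also has its usual value, up to a scalar. The vectors $\mathbf 1-\varepsilon_i$ have determinant $\pm p$. Hence $N_+$ requires $p=0$ in the division ring, while $N_\times$ requires $p\ne0$.

Let $E=\Lambda^+\sqcup\Lambda^\times$ consist of two copies of $\Lambda$. Let $\Gamma=\mathbb G_a^n\rtimes\mathbb G_m^n$, with product $(u,t)(u',t')=(u+t_1u',tt')$. It acts on each coordinate of $\mathbb A^E$ separately, by
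$$x_a\mapsto t_1x_a+a\cdot u\quad(a\in\Lambda^+),\qquad x_a\mapsto t_1^{a_1}\cdots t_n^{a_n}\,x_a\quad(a\in\Lambda^\times).$$

Take independent generic points $x\in\mathbb A^E$ and $\gamma_1,\gamma_2,\gamma_3\in\Gamma$. Let $N$ be the matroid of the coordinates of $\gamma_1x$ over $K(x)$. Let $M$ be the matroid of all coordinates of $\gamma_1x,\gamma_2x,\gamma_3x$ over $K$. Thus $M$ is algebraic in characteristic $p$, and its ground set $\{1,2,3\}\times E$ has $3(4n+2)=12p+18$ elements.

**Claim 1.** *$N^*$ is connected, has rank at least two, and is not linear over any division ring.*

*Proof.* The restriction of $N$ to $\Lambda^\times$ is $N_\times$. Contracting $\varepsilon_1^\times$ amounts to adjoining $t_1$, after which the restriction to $\Lambda^+$ is $N_+$. So $N$ is linear over no division ring. Neither is $N^*$, since the dual of a matroid linear over $\Delta$ is linear over $\Delta^{\mathrm{op}}$.

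For each $i$, the elements $\varepsilon_i^+$, $(\mathbf 1-\varepsilon_i)^+$, $\mathbf 1^+$ and $\varepsilon_1^\times$ are linear forms in $u$ and $t_1$ over $K(x)$, of total rank three. The sum of the first two minus the third is a nonzero multiple of $t_1$. So they form a circuit. Hence $N$ is connected, and so is $N^*$. Finally, $N$ has rank at most $\dim\Gamma=2n$, so $N^*$ has rank at least $2n+2$. ∎

**Claim 2.** *The rank function of $M^*$ satisfies the conditions of Proposition 8.1 with $P=N^*$.*

*Proof.* Let $\{i,j,k\}=\{1,2,3\}$. The point $\gamma_ix$ is generic in $\mathbb A^E$, and $\gamma_j\gamma_i^{-1}$ and $\gamma_k\gamma_i^{-1}$ are independent generic points of $\Gamma$ over it. Since the action is coordinatewise, for $T,T'\subseteq Q\subseteq E$ we get
$$r_M\bigl((i\times Q)\cup(j\times T)\cup(k\times T')\bigr)=|Q|+r_N(T)+r_N(T').$$
In particular $M$ has rank $|E|+2r_N(E)$. The rank formula for the dual now gives
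$$r_{M^*}\bigl((j\times T)\cup(k\times T')\bigr)=|T|+|T'|+r_N(E\setminus T)+r_N(E\setminus T')-2r_N(E),$$
which equals $r_{N^*}(T)+r_{N^*}(T')$. For $q\in E$ it gives
$$r_{M^*}\bigl(\{1,2,3\}\times q\bigr)=2+2r_N(E\setminus q)-2r_N(E)=2r_{N^*}(q)=2.\qquad∎$$

If $M^*$ were algebraic over some field, Claim 2 and Proposition 8.1 would make $N^*$ linear over a division ring. This contradicts Claim 1 and proves Theorem 1.4. ∎
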